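\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Rn}{\mathcal{R}_{\ge 0}}
\newcommand{\Mn}{\mathcal{M}_{\ge 0}}
\newcommand{\Ro}{\mathring{R}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Non-negative Ricci versus positive scalar curvature}
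\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a splitting theorem in which the line of Cheeger and Gromoll is replaced by a closed simply-connected manifold $X$ with a parallel spinor. A closed manifold of non-negative Ricci curvature which is sufficiently Gromov--Hausdorff close to a product $X\times Y$ splits off a Ricci flat deformation of $X$ isometrically. Collapsing is allowed, and if $Y$ is a point then $X$ can be any closed simply-connected Ricci flat manifold. As a consequence, the moduli space of Ricci non-negative metrics decomposes according to special holonomy factors. This separates path-components which no invariant of scalar curvature can separate: in every dimension $n\ge17$ there is a simply-connected manifold with infinitely many Ricci non-negative metrics which lie in different path-components of the moduli space, but are all isotopic through metrics of positive scalar curvature.
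\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A long-standing problem in Riemannian geometry is to find a topological difference between non-negative Ricci curvature and non-negative scalar curvature which does not come from the fundamental group. One can ask this about the existence of metrics, and one can ask it about the topology of the space of all such metrics. The second question is the subject of this paper.

Manifolds will be closed and connected unless we say otherwise, spaces of metrics carry the $C^\infty$-topology, and parallel spinors are understood to be non-zero.

\begin{definition}
We write $\Rn(M)$ for the space of metrics with non-negative Ricci curvature on $M$, and $\Mn(M)=\Rn(M)/\mathrm{Diff}(M)$ for its moduli space. Following \cite{SW}, the spaces of metrics with positive and with non-negative scalar curvature are called $\mathcal P(M)$ and $\mathcal N(M)$.
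\end{definition}

There are many simply-connected manifolds for which $\Rn(M)$ is disconnected, see for example \cite{KS}, \cite{Wr}, \cite{SW}, \cite{De}. In all the examples we know, the reason is that $\mathcal N(M)$ is already disconnected. Schick and Wraith \cite{SW} showed that the invariants of $\mathcal P(M)$ which come from Dirac operators extend to $\mathcal N(M)$. Their argument rests on the theorem of Dai, Wang and Wei \cite{DWW} that a metric with a parallel spinor cannot be deformed to positive scalar curvature. They deduced that $\Rn(K^4\times\Sigma)$ has infinitely many path-components, where $K^4$ is the K3 surface and $\Sigma^{4k-1}$, $k\ge 2$, is a homotopy sphere bounding a parallelisable manifold.

The metrics in this last example are products, and they have positive scalar curvature. So there is no parallel spinor, and from the point of view of scalar curvature they are not rigid in any way. Our main result says that from the point of view of Ricci curvature they are very rigid indeed.

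Recall that the Lichnerowicz Laplacian of a Ricci flat manifold is the operator $\Delta_L=\nabla^*\nabla-2\Ro$ on symmetric $2$-tensors, and that the manifold is called \emph{stable} if $\Delta_L\ge0$. Manifolds with a parallel spinor are stable \cite{Wa}, \cite{DWW}. This covers Calabi--Yau, hyperk\"ahler, $G_2$- and $\mathrm{Spin}(7)$-manifolds and their products, and thus all known simply-connected Ricci flat manifolds.

\begin{theorem}\label{main}
Let $(X,g)$ be a simply-connected Ricci flat manifold, $\mathcal U$ a neighbourhood of $g$ in the space of metrics, $n\in\mathbb N$ and $D>0$. Then there is an $\varepsilon>0$ with the following property. Let $M$ be a Riemannian $n$-manifold with $\Ric\ge0$ and diameter at most $D$, and suppose that
\[
d_{GH}(M,X\times Y)<\varepsilon
\]
for some compact metric space $Y$. Assume that $X$ is stable, or that $Y$ is a point. Then $M$ is isometric to a Riemannian product $(X,g')\times F$, where $g'\in\mathcal U$ is Ricci flat. If $g$ has a parallel spinor, then so does $g'$.
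\end{theorem}

No lower bound on the volume and no upper bound on the curvature is assumed, and $Y$ may be singular. In contrast to the almost splitting theorem of Cheeger and Colding \cite{CC1}, an approximate hypothesis here has an exact conclusion. The condition $\Ric\ge0$ cannot be relaxed to $\Ric\ge-\varepsilon$, even if one only asks for a topological product: the construction of Hupp, Naber and Wang \cite{HNW} gives such metrics on $6$-manifolds with arbitrarily large second Betti number which are arbitrarily close to a K3 surface.

The case where $Y$ is a point needs no information about holonomy or stability, and gives

\begin{corollary}
A simply-connected Ricci flat manifold of positive dimension is not a Gromov--Hausdorff limit of Ricci positive manifolds of bounded dimension.
\end{corollary}

To apply Theorem \ref{main} to spaces of metrics we make the following

\begin{definition}
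For $g\in\Rn(M)$, the theorems of Cheeger--Gromoll \cite{CG} and de Rham split the universal cover as $X_g\times F_g\times\R^q$. Here $X_g$ is the product of those compact irreducible factors which have a parallel spinor, and $F_g$ is the product of the other compact irreducible factors. We call $X_g$ the \emph{special factor} of $g$.

Let $\mathcal M_{\parallel}(X)$ be the moduli space of metrics with a parallel spinor on a simply-connected manifold $X$, and let $\Mn^*(F)\subset\Mn(F)$ consist of the metrics whose special factor is a point.
\end{definition}

\begin{theorem}\label{locconst}
For every manifold $M$, the diffeomorphism types of $X_g$ and $F_g$ are locally constant on $\Rn(M)$. Moreover, the Ricci flat metrics form an open and closed subset of $\Rn(M)$.
\end{theorem}

In particular, a metric with non-trivial special factor cannot be joined to a Ricci positive metric within $\Rn(M)$. This should be compared with the theorem of Aubin \cite{Au} and Ehrlich \cite{Eh}, according to which a Ricci non-negative metric can be deformed to a Ricci positive one as soon as its Ricci tensor is definite at one point.

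\begin{theorem}\label{decomp}
If $M$ is simply-connected, then forming Riemannian products defines a homeomorphism
\[
\coprod_{(X,F)}\mathcal M_{\parallel}(X)\times\Mn^*(F)\longrightarrow\Mn(M).
\]
The union is over all pairs of diffeomorphism types with $X\times F\cong M$, where either factor may be a point.
\end{theorem}

For flat factors, that is, for infinite fundamental groups, structure results of this kind were obtained by Tuschmann and Wiemeler \cite{TW} from the Cheeger--Gromoll theorem.

We now come to applications. The first extends the example of Schick and Wraith from the space of metrics to the moduli space. It also removes the condition $\hat A(X)\neq0$ on which their argument depends.

\begin{theorem}\label{products}
Let $(X,g_X)$ be a simply-connected manifold of positive dimension with a parallel spinor, and let $\Sigma^{4k-1}$, $k\ge2$, be a homotopy sphere which bounds a parallelisable manifold. Then $\Mn(X\times\Sigma)$ has infinitely many path-components which contain metrics of positive scalar curvature but no metric of positive Ricci curvature.
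\end{theorem}

If $X$ itself admits positive scalar curvature, these components become indistinguishable in $\mathcal N$. This gives the difference we were looking for.

\begin{theorem}\label{difference}
Let $n=13$, $n=14$ or $n\ge17$. There is a simply-connected spin manifold $M^n$ with infinitely many metrics in $\Rn(M)\cap\mathcal P(M)$ which lie in pairwise different path-components of $\Mn(M)$, but in a single path-component of $\mathcal P(M)$. In particular, the map $\pi_0\Rn(M)\to\pi_0\mathcal N(M)$ has an infinite fibre.
\end{theorem}

As far as we know, it had not been shown before for any simply-connected manifold that the inclusion $\Rn(M)\subset\mathcal N(M)$ fails to be a weak homotopy equivalence. Theorem \ref{difference} also appears to give the first simply-connected manifolds of even dimension for which $\Mn$ has infinitely many path-components. We should stress what is not proved here. We obtain no new obstruction to the existence of Ricci positive metrics, and we do not know whether the analogue of Theorem \ref{difference} holds for strictly positive Ricci curvature.

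The idea behind Theorem \ref{main} is to replace the harmonic $1$-forms in Bochner's theorem by a harmonic map $u\colon M\to X$. Let $k=du\,du^*-I$ measure the failure of $u$ to be a Riemannian submersion. The formula of Eells and Sampson \cite{ES} contains the curvature of $X$, which has no sign, but since $X$ is Ricci flat this term is quadratic in $k$. So the non-negative terms in the formula are quadratically small in $L^1$. Before taking the trace, the same formula says that these terms make up the Lichnerowicz Laplacian of $k$, up to a quadratic error. If the metric on $X$ is chosen so that $k$ is orthogonal to the kernel of $\Delta_L$, then $k$ is bounded by a higher power of itself, and must vanish. The metric is chosen from Koiso's finite-dimensional family \cite{Ko}. To carry this out under collapse we use analysis on Ricci limit spaces.

The paper is organised as follows. In Section \ref{geom} we deduce Theorems \ref{locconst} and \ref{decomp} from Theorem \ref{main}. Section \ref{limit} contains the linear analysis near a product limit space, and in Section \ref{harmonic} we construct the harmonic maps and prove Theorem \ref{main}. Theorems \ref{products} and \ref{difference} are proved in Section \ref{appl}.

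\section{Proofs of the decomposition results}\label{geom}

We will use the standard fact that a Riemannian product of simply-connected manifolds has a parallel spinor if and only if each factor has one.

\begin{proof}[Proof of Theorem \ref{locconst}] (Assuming Theorem \ref{main}.)
Let $g_i\to g$ in $\Rn(M)$, and put $N_i=X_{g_i}\times F_{g_i}$ and $N=X_g\times F_g$. The dimension $q$ of the Euclidean factor is the rank of a finite index free abelian subgroup of $\pi_1(M)$, so it does not depend on the metric.

The spaces $N_i\times\R^q$ converge to $N\times\R^q$ in the pointed Gromov--Hausdorff sense. Thus any pointed limit $N_\infty$ of the $N_i$ satisfies $N_\infty\times\R^q\cong N\times\R^q$. As $N$ is compact, every line in $N\times\R^q$ is parallel to $\R^q$. Hence the two Euclidean factors agree and $N_\infty\cong N$. Since the $N_i$ are length spaces and $N$ is compact, it follows that their diameters are bounded and that $d_{GH}(N_i,N)\to0$.

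If $g$ is Ricci flat, we apply Theorem \ref{main} with $X=N$ and $Y$ a point. As $\dim N_i=\dim N$, it shows that $g_i$ is Ricci flat for large $i$. So the Ricci flat metrics form an open subset, which is clearly closed.

For general $g$ we apply Theorem \ref{main} with $X=X_g$ and $Y=F_g$. For large $i$ the manifold $N_i$ then has a factor of dimension $\dim X_g$ with a parallel spinor, and so
\begin{equation}\label{dimineq}
\dim X_{g_i}\ge\dim X_g.
\end{equation}
On the universal cover of $M$, consider the orthogonal projections onto $TX_{g_i}$ and $TF_{g_i}$. They are $g_i$-parallel. After passing to a subsequence they therefore converge, smoothly on compact sets, to $g$-parallel projections. The leaves of the limiting distributions have finite diameter, so they give a splitting $N=X'\times F'$. For large $i$ the leaf $X_{g_i}$ through a fixed base point projects to $X'$ by a local diffeomorphism, which is a diffeomorphism because $X'$ is simply-connected. Thus $X_{g_i}$ is a graph over $X'$, and the induced metrics converge smoothly. The same holds for $F_{g_i}$ and $F'$.

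Parallel spinors of unit length on the $X_{g_i}$ subconverge to a parallel spinor on $X'$. So $X'$ is a factor of $X_g$, and \eqref{dimineq} forces $X'=X_g$ and $F'=F_g$. Since the argument applies to every subsequence, $X_{g_i}\cong X_g$ and $F_{g_i}\cong F_g$ for all large $i$, and both factors converge smoothly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decomp}]
The map is continuous, and it is bijective by the existence and uniqueness of the de Rham decomposition. The projection $\Rn(M)\to\Mn(M)$ is open, so $\Mn(M)$ is first countable and every convergent sequence in it lifts to a convergent sequence $g_i\to g$. We have just seen that $X_{g_i}\to X_g$ and $F_{g_i}\to F_g$ in the respective moduli spaces. Hence the inverse is continuous.
\end{proof}

\section{Analysis near a product limit}\label{limit}

Theorem \ref{main} will be proved by contradiction. We may assume $\dim X>0$. A sequence of counterexamples with $\varepsilon\to0$ has a subsequence which converges in the measured Gromov--Hausdorff sense \cite{CC2}, and for which the second factors converge as well. We therefore fix the following situation for this section and the next.

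The $M_i$ are $n$-manifolds with $\Ric\ge0$ and diameter at most $D$, with their volume measures $\m_i$ normalised to have mass one. They converge to $(Z,\m)$, where $Z=X\times Y$ as a metric space. Either $X$ is stable or $Y$ is a point. We have to show that $M_i$ splits as asserted for large $i$.

Let $\pi\colon Z\to X$ be the projection, and let $\psi_i\colon M_i\to Z$ be Gromov--Hausdorff approximations. Functions $f_i$ on $M_i$ \emph{converge uniformly} to $f$ if $\sup|f_i-f\circ\psi_i|\to0$. Every Lipschitz function on $Z$ is such a limit of uniformly Lipschitz functions. Functions on $X$ or $Y$ are also regarded as functions on $Z$, and $\vol$ is the normalised volume measure of $X$. Our sign convention is $\Delta=\dv\nabla$. Constants $C$ do not depend on $i$, and $o(1)$ refers to $i\to\infty$.

Fix $p>\max(n,2)$. For vector-valued functions $w\in W^{2,p}(M_i)$ we use the norm
\[
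\|w\|_*=\|w\|_2+\|\Delta w\|_p .
\]

\begin{lemma}\label{C1}
For each $\delta>0$ there is a $C_\delta$, independent of $i$, such that
\[
\|w\|_\infty+\|dw\|_\infty\le\delta\|\Delta w\|_p+C_\delta\|w\|_2 .
\]
\end{lemma}

\begin{proof}
The heat kernel bound of Li and Yau \cite{LY} and volume comparison give $\|e^{t\Delta}f\|_\infty\le C(1+t^{-n/2p})\|f\|_p$. Since $\Ric\ge0$ we also have $\|d e^{t\Delta}f\|_\infty\le(2t)^{-1/2}\|f\|_\infty$, see \cite[Section 4.7]{BGL}. For $\lambda\ge1$ write $w=\int_0^\infty e^{-\lambda t}e^{t\Delta}(\lambda-\Delta)w\,dt$. This gives
\[
\|w\|_\infty+\|dw\|_\infty\le C\lambda^{\frac n{2p}-\frac12}\bigl(\|\Delta w\|_p+\lambda\|w\|_p\bigr).
\]
Now choose $\lambda$ large, and interpolate $\|w\|_p$ between $\|w\|_2$ and $\|w\|_\infty$.
\end{proof}

We need the following facts about the limit space. Here $\lip f$ denotes the pointwise Lipschitz constant.

\begin{theorem}\label{facts}
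\begin{enumerate}
\item \textup{(\cite{Ch}, \cite{CC2}, \cite{AGS}.)} The measure $\m$ has full support and satisfies a Poincar\'e inequality. There is a symmetric bilinear pairing $\langle df,df'\rangle\in L^\infty(Z)$ of Lipschitz functions, obeying the Leibniz and chain rules, with $|df|=\lip f$ almost everywhere. The Laplacian of $Z$ is the operator associated with the closable form $\mathcal D(f,f')=\int\langle df,df'\rangle\,d\m$.
\item \textup{(\cite[Theorem 5.14]{Gi}.)} If $f$ is $c$-concave, that is, an infimum of functions $\frac12d(\cdot,z)^2+a_z$, then $-\mathcal D(f,\chi)\le n\int\chi\,d\m$ for all Lipschitz $\chi\ge0$.
\item \textup{(\cite{AGS}, \cite{AMS}.)} If $f$, $|df|^2$ and $\chi\ge0$ are Lipschitz and $\Delta f\in L^2$, then
\[
\int\Bigl(-\tfrac12\langle d\chi,d|df|^2\rangle+\Delta f\,\langle d\chi,df\rangle+\chi\,(\Delta f)^2\Bigr)d\m\ge0 .
\]
\item \textup{(\cite{Ho}, \cite[Section 5]{AH}.)} Let $f_i,f_i'$ be uniformly Lipschitz and converge uniformly to $f,f'$. If $\|\Delta f_i\|_2$ is bounded, then the measures $\langle df_i,df_i'\rangle\m_i$ converge weakly to $\langle df,df'\rangle\m$. If $\|\Delta f_i'\|_2$ is bounded too, then $\langle df_i,df'_i\rangle\to\langle df,df'\rangle$ strongly in $L^2$.
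\end{enumerate}
\end{theorem}

A limit measure need not respect a product decomposition of the metric. In our case it does, because $X$ is Ricci flat.

\begin{proposition}\label{measure}
We have $\m=\vol\otimes\m_Y$ for a measure $\m_Y$ on $Y$. If $\phi,\phi'\in C^\infty(X)$ and $\eta$ is a Lipschitz function on $Y$, then on $Z$
\[
\langle d\phi,d\phi'\rangle=g(d\phi,d\phi'),\qquad\langle d\phi,d\eta\rangle=0,\qquad\Delta\phi=\Delta_X\phi .
\]
If $f$ is Lipschitz on $Z$ and $\bar f(y)=\int_Xf(\cdot,y)\,d\vol$, then $\mathcal D(f,\eta)=\mathcal D(\bar f,\eta)$.
\end{proposition}

\begin{proof}
The first two formulae follow by polarisation from $\lip(\phi+\eta)^2=|d\phi|_g^2+(\lip\eta)^2$. Small multiples of $\phi$ and $-\phi$ are $c$-concave on $X$, and hence on $Z$. So $\Delta\phi\in L^\infty(Z)$ by Theorem \ref{facts}(2).

Disintegrate $\m=\int\m_y\,d\m_Y(y)$ into probability measures $\m_y$ on $X$. We insert test functions $\chi(x)\eta(y)$ into the definition of $\Delta\phi$, and into Theorem \ref{facts}(3) with $f=\phi$. No derivative of $\eta$ appears in either. Letting $\phi$ and $\chi$ run through countable dense sets, we see that for almost every $y$
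\[
\int g(d\chi,d\phi)\,d\m_y=-\int\chi\,\Delta\phi(\cdot,y)\,d\m_y ,
\]
and that the inequality in Theorem \ref{facts}(3) holds with $\m_y$ in place of $\m$.

Fix such a $y$. The gradients of finitely many $\phi$ span $TX$, so the first derivatives of the distribution $\m_y$ are bounded by a multiple of $\m_y$. Therefore $\m_y=e^{-v}\vol$ with $v$ Lipschitz, and $\Delta\phi(\cdot,y)=\Delta_X\phi-g(dv,d\phi)$. By the weighted Bochner formula on $X$ and $\Ric_g=0$, the inequality now says that
\[
|\Hess\phi|^2+\Hess v\,(\nabla\phi,\nabla\phi)\ge0
\]
in the sense of distributions. By density this holds for every smooth $\phi$.

Given $x\in X$, choose functions $\phi_j$ with $\Hess\phi_j(x)=0$ such that $g^{-1}$ lies in the interior of the convex cone spanned by the $\nabla\phi_j\otimes\nabla\phi_j$ at $x$. Near $x$ we then have $g^{-1}=\sum a_j\nabla\phi_j\otimes\nabla\phi_j$ with smooth $a_j>0$, and so $\Delta_Xv\ge-\sum a_j|\Hess\phi_j|^2$. Thus for every $\delta>0$ we have $\Delta_Xv\ge-\delta$ near every point. Hence $v$ is subharmonic, and so constant. This proves that $\m=\vol\otimes\m_Y$ and $\Delta\phi=\Delta_X\phi$.

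The last assertion is now clear when $f=\phi(x)\eta'(y)$, since $\langle d\eta',d\eta\rangle$ depends only on $y$. A general $f$ is the uniform limit of uniformly Lipschitz functions $\sum_j\chi_j(x)f(x_j,y)$, formed with finer and finer partitions of unity on $X$. Both sides of the identity are continuous under such limits.
\end{proof}

Embed $X$ isometrically by $\iota\colon X\to\R^m$, and let $\rho$ be the nearest point projection from a tubular neighbourhood onto $X$. For a map $u\colon M_i\to X$ and a local orthonormal frame $(e_a)$ of $M_i$, we put
\[
u_a=du(e_a),\qquad G(u)=\sum_au_a\otimes u_a\in\Gamma(u^*S^2TX).
\]
The tension field of $u$ with respect to a metric $g'$ on $X$ is denoted by $\tau_{g'}(u)$. In particular $\tau_g(u)$ is the tangential part of $\Delta u$.

\begin{definition}
A sequence of smooth maps $u_i\colon M_i\to X\subset\R^m$ is \emph{admissible} if it converges uniformly to $\pi$ and $\|u_i\|_*$ is bounded.
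\end{definition}

By Lemma \ref{C1}, admissible maps are uniformly Lipschitz. Theorem \ref{facts}(4) and Proposition \ref{measure} then give
\begin{equation}\label{adm}
\|G(u_i)-g^{-1}\|_p\to0,\qquad (u_i)_*\m_i\to\vol\ \text{ weakly}.
\end{equation}

\begin{lemma}\label{approx}
There is an admissible sequence with $\|\tau_g(u_i)\|_p\to0$.
\end{lemma}

\begin{proof}
Choose smooth $f_i\colon M_i\to\R^m$ converging uniformly to $(1-\Delta_X)\iota$, and put $v_i=(1-\Delta)^{-1}f_i$. By the maximum principle $v_i$ and $\Delta v_i$ are uniformly bounded, so the $v_i$ are uniformly Lipschitz. By Theorem \ref{facts}(4), each uniform limit $v$ of a subsequence solves $(1-\Delta)v=(1-\Delta_X)\iota$ on $Z$. Proposition \ref{measure} shows that $v=\iota\circ\pi$.

So $v_i\to\iota\circ\pi$ and $\Delta v_i=v_i-f_i\to\Delta_X\iota$ uniformly, and the products $\langle dv_i^a,dv_i^b\rangle$ converge to $g(d\iota^a,d\iota^b)$ in $L^p$. Put $u_i=\rho\circ v_i$. By the chain rule $\Delta u_i$ converges in $L^p$ to $\Delta_X(\rho\circ\iota)=\Delta_X\iota$, which is normal to $X$.
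\end{proof}

Let $E\to X$ be a tensor bundle and let $L=\nabla^*\nabla+Q$, where $Q$ is a symmetric endomorphism of $E$. Given an admissible sequence, let $L_i=\nabla^*\nabla+Q\circ u_i$ be the corresponding operator on $u_i^*E$. For an orthonormal basis $(h_\alpha)$ of $\ker L$ we set
\[
\Pi_iw=\sum_\alpha\Bigl(\int\langle w,h_\alpha\circ u_i\rangle\,d\m_i\Bigr)h_\alpha\circ u_i .
\]
We regard $E$ as a subbundle of a trivial bundle, so that $\|w\|_*$ is defined for sections $w$ of $u_i^*E$. The next result is the only place where stability is used.

\begin{proposition}\label{gap}
Suppose that $L\ge0$ or that $Y$ is a point. Then for large $i$ the operator $L_i+\Pi_i\colon W^{2,p}\to L^p$ is invertible, and $\|w\|_*\le C\|(L_i+\Pi_i)w\|_p$.
\end{proposition}

\begin{proof}
As the $u_i$ are uniformly Lipschitz, $|\nabla^*\nabla w+\Delta w|\le C|dw|+C(1+|\Delta u_i|)|w|$. Hence by Lemma \ref{C1}
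\[
\|w\|_*\le C\bigl(\|(L_i+\Pi_i)w\|_p+\|w\|_2\bigr).
\]
If the asserted estimate fails, then along a subsequence there are $w_i$ with $\|w_i\|_2=1$ and $\|(L_i+\Pi_i)w_i\|_p\to0$. The norms $\|w_i\|_*$ are bounded, so we may assume that the $w_i$ converge uniformly to a Lipschitz section $w\ne0$ of $\pi^*E$.

The inner product of the covariant derivatives of two sections can be written in terms of the pairings of their components with each other and with the components of $u_i$. So Theorem \ref{facts}(4) allows us to pass to the limit in the weak form of the equation. With $\Pi$ the orthogonal projection of $L^2(\pi^*E)$ onto $\ker L$, we obtain
\[
\int\bigl(\langle\nabla w,\nabla z\rangle+\langle Qw+\Pi w,z\rangle\bigr)d\m=0
\]
for all Lipschitz sections $z$ of $\pi^*E$.

Let $Lh=\lambda h$ on $X$, put $f=\langle w,h\rangle$, and take $z=\eta(y)h(x)$. Proposition \ref{measure} gives
\[
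\int\langle\nabla w,\nabla z\rangle\,d\m=\mathcal D(f,\eta)+\int\eta\,\langle w,\nabla^*\nabla h\rangle\,d\m .
\]
For $\eta=\bar f$ the equation therefore becomes
\[
\mathcal D(\bar f,\bar f)+\lambda\|\bar f\|_2^2=0\quad\text{if }\lambda\neq0,\qquad
\mathcal D(\bar f,\bar f)+\Bigl(\int\bar f\,d\m\Bigr)^2=0\quad\text{if }\lambda=0 .
\]
If $\lambda\ge0$ this forces $\bar f=0$, using the Poincar\'e inequality when $\lambda=0$. If $Y$ is a point, then $\mathcal D(\bar f,\bar f)=0$, and $\bar f=0$ for every $\lambda$. So for each $y$ the section $w(\cdot,y)$ is orthogonal to all eigensections of $L$, which contradicts $w\ne0$.

This proves the estimate. Invertibility follows because $L_i+\Pi_i$ has index zero.
\end{proof}

\section{Harmonic maps and the splitting theorem}\label{harmonic}

Let $\E=\ker\Delta_L$, with its $L^2$-norm $|\cdot|$ and an orthonormal basis $(h_\alpha)$. On a Ricci flat manifold, the trace and the divergence intertwine $\Delta_L$ with the Hodge Laplacian. As $b_1(X)=0$, the elements of $\E$ are therefore divergence free and have constant trace.

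We first need a supply of target metrics. The following is a version of Koiso's construction \cite{Ko}. The error terms can be taken in any fixed $C^r$-norm.

\begin{lemma}\label{koiso}
For $s$ near $0$ in $\E$ there are smooth metrics $g_s=g+s+O(|s|^2)$ and elements $e(s)\in\E$, both depending analytically on $s$, such that $e(0)=0$ and, for some $\theta>0$,
\[
\Ric(g_s)=e(s)+O(|s|\,|e(s)|),\qquad\Bigl|\int_X\scal(g_s)\,dV_{g_s}\Bigr|\le C|e(s)|^{1+\theta}.
\]
If $g$ has a parallel spinor, $s$ is small and $e(s)=0$, then $g_s$ has a parallel spinor.
\end{lemma}

\begin{proof}
Let $W(g')=\tr_{g'}(\nabla^{g'}-\nabla^g)$ and $\mathcal F(g')=\Ric(g')-\frac12\mathcal L_{W(g')}g'$, where $\mathcal L$ is the Lie derivative. This is an analytic map between H\"older spaces, and its derivative at $g$ is $\frac12\Delta_L$. The analytic implicit function theorem gives metrics $g_s=g+s+O(|s|^2)$ with $e(s):=\mathcal F(g_s)\in\E$. They are smooth by elliptic regularity.

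Apply the Bianchi operator $\dv-\frac12d\tr$ of $g_s$ to $e(s)$. It annihilates $\Ric(g_s)$, while the Bianchi operator of $g$ annihilates $\E$. Therefore
\[
(\nabla^*\nabla-\Ric(g_s))W(g_s)=O(|s|\,|e(s)|).
\]
The operator on the left is invertible for small $s$, because $X$ has no non-zero parallel vector field. This gives the first estimate.

The total scalar curvature $S(s)$ of $g_s$ is an analytic function with $S(0)=0$, and the first variation formula gives $|\nabla S|\le C|e(s)|$. The second estimate is now the {\L}ojasiewicz gradient inequality $|S|\le C|\nabla S|^{1+\theta}$.

Finally, the zero set of $e$ is real analytic, so its points near $0$ are joined to $0$ by piecewise smooth paths within it. These are paths of Ricci flat metrics, and the existence of a parallel spinor is preserved along such paths by \cite[Corollary 3]{AKWW}.
\end{proof}

\begin{proposition}\label{maps}
For large $i$ there are $s_i\in\E$ with $s_i\to0$ and an admissible sequence of harmonic maps $u_i\colon M_i\to(X,g_{s_i})$, such that $k_i=G(u_i)-g_{s_i}^{-1}$ satisfies
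\begin{equation}\label{orth}
\int\langle k_i,h\circ u_i\rangle\,d\m_i=0\qquad\text{for all }h\in\E .
\end{equation}
\end{proposition}

The pairing in \eqref{orth} is the natural one between $S^2TX$ and $S^2T^*X$.

\begin{proof}
Let $u_i^0$ be the maps of Lemma \ref{approx}. For a small section $w$ of $(u_i^0)^*TX$, let $\mathcal T_i(w,s)$ be the orthogonal projection of $\tau_{g_s}(\rho(u_i^0+w))\in\R^m$ to $(u_i^0)^*TX$. It vanishes if and only if $\rho(u^0_i+w)$ is harmonic for $g_s$. We have
\[
\tau_{g_s}(u)=\tau_g(u)+A_s(G(u)),\qquad A_s=\nabla^{g_s}-\nabla^g .
\]
So by Lemma \ref{C1}, $\mathcal T_i$ is a map into $L^p$ which is defined for $\|w\|_*+|s|$ less than a constant independent of $i$, and whose first two derivatives are bounded independently of $i$.

The derivative of $\mathcal T_i$ with respect to $w$ at $(0,0)$ is the Jacobi operator $w\mapsto-\nabla^*\nabla w+\sum_aR(w,u_a)u_a$ of $u=u_i^0$. As $g$ is Ricci flat, the curvature term is bounded by $C|G(u^0_i)-g^{-1}|\,|w|$. By \eqref{adm} its operator norm tends to zero. Proposition \ref{gap}, applied to $\nabla^*\nabla$ on $TX$, whose kernel is trivial, now shows that this derivative has a uniformly bounded inverse.

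Next, $A_s(g^{-1})=\dv s-\frac12d\tr s+O(|s|^2)=O(|s|^2)$. Hence $\|\mathcal T_i(0,s)\|_p\le C|s|^2+o(1)$, uniformly in $s$. The implicit function theorem yields a ball in $\E$, independent of $i$, on which there are solutions $w_i(s)$ of $\mathcal T_i=0$ for large $i$. They depend continuously on $s$ and satisfy
\[
\|w_i(s)\|_*\le C|s|^2+o(1).
\]
The harmonic maps $u_{i,s}=\rho(u^0_i+w_i(s))$ are smooth by elliptic regularity. Define
\[
\Theta_i(s)=\sum_\alpha\Bigl(\int\langle G(u_{i,s})-g_s^{-1},h_\alpha\circ u_{i,s}\rangle\,d\m_i\Bigr)h_\alpha\in\E .
\]
Raising indices with $g$, we have $g_s^{-1}=g^{-1}-s+O(|s|^2)$. So \eqref{adm} and the bound on $w_i(s)$ give $|\Theta_i(s)-s|\le C|s|^2+o(1)$. For each small $r$ and all large $i$, the map $s\mapsto s-\Theta_i(s)$ therefore preserves the closed ball of radius $r$. By Brouwer's theorem $\Theta_i$ has zeros $s_i\to0$, and we put $u_i=u_{i,s_i}$.
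\end{proof}

The last ingredient is the Eells--Sampson formula before taking the trace. Primes refer to a metric $g'$ on $X$, which we also use to identify symmetric tensors with endomorphisms. Thus $\Ro'(v\otimes v)=R'(\cdot,v)v$ and $\Ro'(I)=\Ric'$. We omit composition with $u$ from the notation.

\begin{lemma}\label{bochner}
Let $u\colon M\to(X,g')$ be harmonic. Put $k=G(u)-I$ and $L'=\nabla'^*\nabla'-2\Ro'$. Then
\begin{equation}\label{tensor}
\tfrac12L'k=\Ric'-P+\sym\bigl((\Ric'+\Ro'k)\,k\bigr),
\end{equation}
where
\[
P=\sum_{a,b}\nabla du(e_a,e_b)\otimes\nabla du(e_a,e_b)+\sum_{a,b}\Ric_M(e_a,e_b)\,u_a\otimes u_b .
\]
Consequently
\begin{equation}\label{trace}
\int_M\tr P=\int_M\bigl(\scal'+2\langle\Ric',k\rangle+\langle\Ro'k,k\rangle\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For a harmonic map, the Weitzenb\"ock formula \cite{ES} reads
\[
(\tr\nabla^2du)(e_a)=du(\Ric_Me_a)-\sum_bR'(u_a,u_b)u_b ,
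\]
and the last sum is $\Ro'(G)u_a$. The product rule gives $-\frac12\nabla'^*\nabla'G=P-\sym(\Ro'(G)\,G)$. Substituting $G=I+k$ we obtain \eqref{tensor}. For \eqref{trace} take the trace and integrate, using $\tr\Ro'k=\langle\Ric',k\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Lemma \ref{bochner} to the maps of Proposition \ref{maps}, writing $u=u_i$, $k=k_i$, $s=s_i$, $g'=g_s$ and $e=e(s)$. Let $p'\in(1,2)$ be the exponent conjugate to $p$. The tensors $k$ are uniformly bounded, and $\|k\|_{p'}\to0$ by \eqref{adm}. Hence
\begin{equation}\label{small}
\|k\|_2^2\le C\|k\|_{p'}^{p'}=o(1)\|k\|_{p'} .
\end{equation}

We first estimate $P$. By Lemma \ref{koiso}, the function $\scal'$ has $C^1$-norm at most $C|e|$, and its integral against $\vol$ is $o(1)|e|$. Since $u_*\m_i\to\vol$, its integral over $M_i$ is $o(1)|e|$ as well. The hypothesis $\Ric_{M_i}\ge0$ makes $P$ positive semi-definite, so $|P|\le\tr P$. From \eqref{trace} and \eqref{small} we get
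\begin{equation}\label{Psmall}
\|P\|_1\le o(1)\bigl(|e|+\|k\|_{p'}\bigr).
\end{equation}
Together with \eqref{tensor} and Lemma \ref{koiso} this gives
\begin{equation}\label{key}
\|L'k-2e\|_1\le o(1)\bigl(|e|+\|k\|_{p'}\bigr).
\end{equation}

Next we estimate $k$ by duality. Apply Proposition \ref{gap} to $L=\Delta_L$. On sections of $u^*S^2T^*X$ we have $\|(L'-L_i)w\|_p\le C|s|\,\|w\|_*$, so $L'+\Pi_i$ also has a uniformly bounded inverse. Given $f\in L^p$, solve $L'w+\Pi_iw=f$. Then $\|w\|_\infty\le C\|f\|_p$ by Lemma \ref{C1}, and by \eqref{orth}
\[
\int\langle k,f\rangle\,d\m_i=\int\langle k,L'w\rangle\,d\m_i=\int\langle L'k,w\rangle\,d\m_i\le C\|L'k\|_1\|f\|_p .
\]
Thus $\|k\|_{p'}\le C\|L'k\|_1$, and for large $i$ we deduce from \eqref{key} that
\begin{equation}\label{kbound}
\|k\|_{p'}\le C|e| .
\end{equation}

It remains to estimate $e$. Since $u$ is harmonic, $\nabla'^*\nabla'(e\circ u)$ is minus the contraction of $\nabla'^2e$ with $G(u)$. As $\Delta_Le=0$, it follows that $|L'(e\circ u)|\le C(|k|+|s|)|e|$ at every point. By \eqref{small} and \eqref{kbound},
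\[
\int\langle L'k,e\circ u\rangle\,d\m_i=\int\langle k,L'(e\circ u)\rangle\,d\m_i=o(1)|e|^2 .
\]
On the other hand, \eqref{key}, \eqref{kbound} and \eqref{adm} show that the left hand side is $(2+o(1))|e|^2$.

For large $i$ we conclude that $e=0$. So $g'$ is Ricci flat, $k=0$ by \eqref{kbound}, and $P=0$ by \eqref{Psmall}. This means that $u$ is a Riemannian submersion with $\nabla du=0$. Its vertical and horizontal distributions are then parallel, so $u$ is a flat bundle whose total space is locally a Riemannian product. As $X$ is simply-connected, $M_i$ is isometric to the product of $(X,g')$ with a fibre.

Since $s_i\to0$ we have $g'\in\mathcal U$ for large $i$, and the statement about parallel spinors is part of Lemma \ref{koiso}. This contradicts the choice of the $M_i$ as counterexamples.
\end{proof}

\section{Applications via the $s$-invariant}\label{appl}

The Kreck--Stolz invariant \cite{KS} need not be defined on $X\times\Sigma$. Theorem \ref{decomp} allows us to evaluate it on the factor $\Sigma$ instead.

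\begin{proof}[Proof of Theorem \ref{products}]
Wraith \cite{Wr} constructed Ricci positive metrics $g_0,g_1,g_2,\dots$ on $\Sigma$ for which the absolute values of the Kreck--Stolz invariants are pairwise different. By \cite{SW}, this absolute value takes the same value on any two positive scalar curvature metrics in one path-component of $\mathcal N(\Sigma)/\mathrm{Diff}(\Sigma)$. So the $g_j$ lie in different path-components of $\Mn(\Sigma)$. Being Ricci positive, they belong to $\Mn^*(\Sigma)$.

By Theorem \ref{decomp}, the metrics $g_X+g_j$ lie in different path-components of $\Mn(X\times\Sigma)$. They have positive scalar curvature. Every metric in one of these path-components has a Ricci flat factor, and so is not Ricci positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{difference}]
Let $V^6$ be a quintic threefold with a Calabi--Yau metric, and let $J^7$ be a simply-connected manifold with holonomy $G_2$, see \cite{Jo}. The spin bordism groups vanish in dimensions $6$ and $7$, so both manifolds admit metrics of positive scalar curvature by \cite{GL}.

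Let $X$ be one of $V$, $J$, $V\times V$ and $V\times J$. It has a metric $g_X$ with a parallel spinor, and a metric $h$ of positive scalar curvature. The manifolds $M=X\times S^{4k-1}$ with $k\ge2$ realise the dimensions $13$, $14$ and all $n\ge17$. By the previous proof, the metrics $g_X+g_j$ lie in different path-components of $\Mn(M)$.

Fix $j$, and consider the piecewise linear path with vertices
\[
g_X+g_j,\qquad g_X+\delta g_j,\qquad h+\delta g_j,\qquad h+Rg_j,\qquad h+Rg_0,\qquad h+g_0 .
\]
It consists of product metrics. On the first, third and fifth segments, one factor has positive and the other non-negative scalar curvature. On the second segment the scalar curvature of $\delta g_j$ dominates if $\delta$ is small, and on the fourth that of $h$ dominates if $R$ is large. Hence every $g_X+g_j$ lies in the path-component of $h+g_0$ in $\mathcal P(M)$.
\end{proof}

\end{document}
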